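\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}{\mathtt n}
\newcommand{\tN}{\mathtt N}
\newcommand{\ta}{\mathtt a}
\newcommand{\te}{\mathtt e}
\newcommand{\mB}{\mathcal B}
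\newcommand{\mD}{\mathcal D}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mO}{\mathcal O}
\newcommand{\mT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{{\bf Quasi-periodic incompressible Euler flows\\ with arbitrary forcing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We show that the incompressible Euler equation on $\T^d$, $d\ge2$, has time-quasi-periodic solutions for every sufficiently regular external force with zero average and Diophantine frequency vector. No smallness or symmetry of the force is required, the frequency vector is fixed, and smooth forces give smooth solutions. The mean velocities of these solutions fill a set of density one at infinity and, for small forces, most of every unit cube. The proof combines a Nash-Moser iteration with a reduction of the linearized operator to resonant blocks of bounded size.

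\tableofcontents

\section{Introduction}

We study the forced Euler equation
\begin{equation}\label{euler0}
\pa_tU+U\cdot\nabla U+\nabla p=f(\om t,x),\qquad \dv U=0,
\end{equation}
on the torus $\T^d$, $\T:=\R/2\pi\Z$, where $d\ge2$, $\om\in\R^\nu$ and $f:\T^\nu\times\T^d\to\R^d$. The value $\nu=0$, that is, a stationary force, is allowed. Quasi-periodic solutions with frequency $\om$ are given by functions $U,p$ of $(\ph,x)\in\T^\nu\times\T^d$ satisfying
\begin{equation}\label{euler}
\om\cdot\pa_\ph U+U\cdot\nabla U+\nabla p=f(\ph,x),\qquad\dv U=0.
\end{equation}
Write $\la\cdot\ra$ for the average in $(\ph,x)$, and $f_0(\ph)$ for the average of $f$ in $x$. If \eqref{euler} has a solution, then $\la f\ra=0$. We write $\om\in DC(\gamma,\tau)$ if
\[
|\om\cdot\ell|\ge\gamma|\ell|^{-\tau}\qquad\forall\ell\in\Z^\nu\setminus\{0\},
\]
and we call $\om$ Diophantine if this holds for some $\gamma,\tau>0$. We may and do assume that $\tau$ is an integer larger than $\nu+d$.

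Baldi and Montalto \cite{BM} solved \eqref{euler} near a constant field $\zeta$ when $d=3$, the force is small, and $f(-\ph,-x)=-f(\ph,x)$. Their solutions exist for the pairs $(\om,\zeta)$ in a set of asymptotically full measure, which depends on $f$. Our first result removes the restrictions on the dimension, on the size of the force and on its parity, and it holds for every Diophantine $\om$.

\begin{theorem}[Arbitrary forces]\label{thm1}
Let $d\ge2$, $\nu\ge0$, $\tau>\nu+d$ and $\bar s\ge2$ be integers. There exist $q,\bar\mu\in\mathbb N$ and $c>0$, depending only on these data, with the following property. Let $\om\in DC(\gamma,\tau)$ for some $\gamma>0$, and let $f\in C^q(\T^{\nu+d},\R^d)$, $\la f\ra=0$. For every sufficiently large $R$ there is a Borel set $\Omega_R\subset[-R,R]^d$ with
\[
|[-R,R]^d\setminus\Omega_R|\le R^{d-c}
\]
such that, for every $\zeta\in\Omega_R$, equation \eqref{euler} has a solution $(U,p)$ with
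\[
\la U\ra=\zeta,\qquad\|U-\zeta-(\om\cdot\pa_\ph)^{-1}f_0\|_{C^{\bar s}}\le R^{-c}.
\]
If $f\in C^{q'}$, $q'\ge q$, then $U,p\in C^{q'-\bar\mu}$. If $f$ is odd in $(\ph,x)$, then $U,p$ can be taken even.
\end{theorem}

The second result concerns the regime of \cite{BM}. We set $L:=\om\cdot\pa_\ph+\zeta\cdot\nabla$ and $f_{\rm sol}:=f-\nabla\Delta^{-1}\dv f$.

\begin{theorem}[Small forces]\label{thm2}
The constants $q,\bar\mu,c$ and a number $\e_0=\e_0(d,\nu,\tau,\bar s)>0$ can be chosen so that the following holds. Let $\e\in(0,\e_0)$, $\om\in DC(\e^c,\tau)$, $\|f\|_{C^q}\le\e$ and $\la f\ra=0$. Every unit cube $Q\subset\R^d$ contains a Borel set $\Omega_\e$ with $|Q\setminus\Omega_\e|\le\e^c$ such that, for every $\zeta\in\Omega_\e$, equation \eqref{euler} has a solution with $\la U\ra=\zeta$ and
\[
\|U-\zeta\|_{C^{\bar s}},\ \|p\|_{C^{\bar s}}\le\e^{3/4},\qquad\|U-\zeta-L^{-1}f_{\rm sol}\|_{C^{\bar s}}\le\e^{3/2}.
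\]
The statements on regularity and parity in Theorem \ref{thm1} also hold.
\end{theorem}

Theorem \ref{thm2} contains Theorem 1.1 of \cite{BM}, see Remark \ref{rem:fubini}. Neither of the two remaining hypotheses, on $\la f\ra$ and on $\om$, can be dropped.

\begin{corollary}\label{cor}
If $\om$ is Diophantine and $f\in C^\infty$, then \eqref{euler} has a $C^\infty$ solution if and only if $\la f\ra=0$. If $\om$ is not Diophantine, there is $f\in C^\infty$ with $\la f\ra=0$ for which \eqref{euler} has no $C^1$ solution.
\end{corollary}

For $\nu=0$ this says that every smooth vector field on $\T^d$ with zero average is of the form $U\cdot\nabla U+\nabla p$ with $U,p$ smooth and $\dv U=0$.

A set of mean velocities of size at least a power of $\e$ has to be excluded in Theorem \ref{thm2}. Indeed, with $u=U-\zeta$, the Fourier coefficients of a solution satisfy
\[
|\widehat{f_{\rm sol}}(\ell,j)|\le|\om\cdot\ell+\zeta\cdot j|\,\|u\|_{C^0}+C|j|\,\|u\|_{C^0}^2 .
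\]
If $j\ne0$ and the left side is of order $\e$, there is no solution with $\|u\|_{C^0}\le\e^{3/4}$ for $\zeta$ in a slab of width of order $\e^{1/4}$. We do not determine the best exponent $c$, and we prove nothing about the stability of the solutions.

\bigskip
\noindent
\emph{Related literature: Euler equations.}
The closest result to ours is \cite{BM}. Franzoi and Montalto \cite{FM} proved, for $d=2$ and small odd forces, that such solutions are inviscid limits of quasi-periodic Navier-Stokes flows. At fixed viscosity, small forces are treated in any dimension in \cite{Mon}. Large forces which travel or oscillate at high speed are considered in \cite{CMT} for the two-dimensional non-resistive MHD system and in \cite{BFMT} for the $\beta$-plane equation. In Theorem \ref{thm1} the force and its frequency are given, and the large parameter is the mean velocity of the solution. For $f=0$, quasi-periodic and almost periodic flows are built by gluing localized profiles in \cite{CF,EPT,FM2}, where no small divisors arise.

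\medskip
\noindent
\emph{Related literature: KAM theory.}
Straightening the transport term before studying the linearized operator is the approach of \cite{FGMP,BLM,BM}. Keeping resonant sites together in blocks, and measuring the transversality of blocks through resultants, goes back to Eliasson \cite{E1,E2}; see He and You \cite{HY} for general analytic linear systems. Inverting the linearized operator without diagonalizing it is the point of view of Craig and Wayne \cite{CW}, Bourgain \cite{Bo}, and Berti and Bolle \cite{BB}. The use of semialgebraic sets to eliminate resonances is also due to Bourgain \cite{Bo}. Apart from a perturbation bound for eigenvalues and basic facts on semialgebraic sets, both stated below, our proof is self-contained.

\subsection{Description of the strategy}

Once the transport term has been straightened, the linearized operator becomes $L+T$, where $T$ is a small, non-selfadjoint, matrix-valued operator of order zero. In \cite{BM} the parity of the force makes it possible to cancel the principal symbol of $T$. Without parity, this symbol defines a family of quasi-periodic linear systems indexed by the direction of the space frequency, related to the amplitude equations of \cite{FV}. Their exponents vary with the direction, so that one cannot expect to avoid all resonances by a choice of parameters. Moreover, since $\om$ is fixed, no parameter separates eigenvalues with the same space frequency. We therefore keep the resonances, and we bound the number of eigenvalues that take part in each of them.

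\begin{itemize}
\item {\bf Reduction of the highest order term.} The straightening map is an additional unknown. The resulting system is quadratic, and its linearization is reduced to $L+T$ in Section \ref{sec:lin}.

\item {\bf Reduction to blocks.} In Section \ref{sec:blocks} we conjugate $L+T$, scale by scale, to a block-diagonal operator plus a small remainder. A step can be performed whenever at most $K:=d^4+1$ nearby eigenvalues are close to one another.

\item {\bf High space frequencies.} There $T$ is almost translation invariant, and at most $d$ eigenvalues cluster for any Diophantine $(\om,\zeta)$. It follows that $K+1$ eigenvalues cannot move in parallel when $\zeta$ varies (Section \ref{sec:high}).

\item {\bf Measure estimate.} At later scales, $K+1$ given eigenvalues cluster only for a small set of $\zeta$. The exponent in this estimate does not deteriorate, because at each scale the eigenvalues are approximated by semialgebraic functions, whose flat pieces can be discarded (Section \ref{sec:meas}). This allows us to work in finite regularity.

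\item {\bf Nonlinear iteration.} The Nash-Moser scheme of Section \ref{sec:NM} is run for all $\zeta$ and stopped where no approximate inverse is available. The linear theory is applied only once, to its limit.
\end{itemize}

\section{Norms and linear operators}\label{sec:norms}

{\bf Notations.} We put $\tn:=\nu+d$, $k=(\ell,j)\in\Z^\nu\times\Z^d$ and $\lm:=(\om,\zeta)$. On vectors, $|\cdot|$ is the sup norm, and $\la k\ra:=\max\{1,|k|\}$. The symbol $\|\cdot\|$ denotes the $L^2$ or $\ell^2$ norm and the corresponding operator norm. A trigonometric polynomial has degree at most $N$ if its frequencies satisfy $|k|\le N$; the projection on these is $\Pi_N$. For a set of parameters, $|E|$ is the outer Lebesgue measure. Cubes are half-open, and dyadic cubes are obtained by bisecting a given unit cube $Q$. Until Section \ref{sec:end}, constants $C$ depend only on $\nu,d,\tau,\bar s$. In particular they do not depend on the size of $\lm$.

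\subsection{Matrices and decay norms}

Let $X^0:=\Z^\tn\times\{1,\dots,d\}$, and let $X\subset X^0$ be the subset where $j\ne0$. We identify $\ell^2(X)$ with the space of vector fields with zero average in space. Here and in Sections \ref{sec:blocks}--\ref{sec:meas}, the letters $x,y$ denote \emph{sites}, that is, elements of $X^0$. The frequency of $x$ is $k_x=(\ell_x,j_x)$. We set $|x-y|:=|k_x-k_y|$ and $\mB(k_0,R):=\{x:|k_x-k_0|\le R\}$. The group $\Gamma:=\Z^\nu\times\{0\}$ acts on $X$ by translations. A matrix $A$ is \emph{$\Gamma$-invariant} if $A_{x+k,y+k}=A_{xy}$ for $k\in\Gamma$. The matrix of $L$ is $\Lambda:=\diag(\ii\lm\cdot k_x)$.

Fix an integer $s>\tn$. For a function $\phi$ of $\zeta$ on a cube $W$ of side $\rho\le1$, and for a matrix $A$ with such entries, define
\begin{equation}\label{normW}
|\phi|_W:=\sum_{|\alpha|\le s}\frac{\rho^{|\alpha|}}{\alpha!}\sup_W|\pa_\zeta^\alpha\phi|,
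\qquad
\|A\|_{N,W}:=\max_{A'=A,A^T}\ \sup_x\sum_y\Big(1+\frac{|x-y|}N\Big)^s|A'_{xy}|_W ,
\end{equation}
where $|\alpha|$ is the length of the multi-index. If $W$ is a point, $|\phi|_W$ is the modulus of $\phi$ there. Both norms are submultiplicative. They do not increase when $W$ shrinks or $N$ grows, and $\|A(\zeta)\|\le\|A\|_{N,W}$. If $W'\subset W$ has side $\rho'$ and $\zeta_0\in W'$, then
\begin{equation}\label{freeze}
|\phi-\phi(\zeta_0)|_{W'}\le2(\rho'/\rho)|\phi|_W .
\end{equation}
If $A^{\rm far}$ is obtained from $A$ by keeping only some entries with $|x-y|\ge R$, then
\begin{equation}\label{tail}
\|A^{\rm far}(\zeta)\|\le(N/R)^s\|A\|_{N,W},\qquad
\|A^{\rm far}\|_{2R,W}\le(3N/2R)^s\|A\|_{N,W}.
\end{equation}

\subsection{Matrices of bounded size}

\begin{lemma}\label{lem:mat}
Let $A_1,A_2$ be square matrices of size at most $K$, each at distance at most $M\ge1$ from a multiple of the identity.

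$(i)$ If their spectra are at distance at least $\delta\in(0,1]$, the map $Y\mapsto A_1Y-YA_2$ has an inverse of norm at most $C(M/\delta)^{K^2}$.

$(ii)$ If they have the same size and $\|A_1-A_2\|\le\eta\le1$, their eigenvalues can be paired, with multiplicity, at distance at most $CM\eta^{1/K}$.
\end{lemma}

\begin{proof}
$(i)$ The map acts on a space of dimension at most $K^2$. In a Schur basis its diagonal entries have modulus at least $\delta$, and its nilpotent part has norm at most $CM$. The Neumann series is finite and gives the bound. Item $(ii)$ is the Ostrowski-Elsner theorem \cite[Chapter VIII]{Bh}, applied after subtracting a multiple of the identity.
\end{proof}

\section{The linearized operator}\label{sec:lin}

In this section $f$ has zero average in $x$; we reduce to this case in Section \ref{sec:end}. Let $\PP$ be the orthogonal projection on divergence-free fields with zero average in $x$. Its kernel consists of the fields $\nabla\phi+c(\ph)$, which we call \emph{closed}. We look for a zero $w=(u,\beta)$ of $\mF=(\mF_1,\mF_2)$,
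\begin{equation}\label{defF}
\mF_1(w):=Lu+\PP(u\cdot\nabla u)-\PP f,\qquad
\mF_2(w):=L\beta+u\cdot\nabla\beta+u,
\end{equation}
where $u=\PP u$ and $\beta:\T^\tn\to\R^d$ has zero average. If $\mF_1=0$, then $U=\zeta+u$ and $p=\Delta^{-1}\dv(f-u\cdot\nabla u)$ solve \eqref{euler}. We denote by $\mH_N$ the space of such real pairs of degree at most $N$, with the $L^2$ norm. Note that $\mF_1=\PP\mF_1$ and $\la\mF_2\ra=0$.

Put $\mT:=L+u\cdot\nabla$ and $A:=\Id+D\beta$, where $D$ is the Jacobian matrix in $x$. The linearized operator is
\[
\mL(v,b)=(\mL_1v,\ \mT b+Av),\qquad\mL_1v:=\PP(\mT v+Du\,v).
\]

\subsection{Reduction of the highest order term}

Let $w$ be small in $C^2$. Then $\Psi(\ph,x):=(\ph,x+\beta(\ph,x))$ is a diffeomorphism. The pull-back $\Psi^*a:=A^T(a\circ\Psi)$ is a bijection of the closed fields, hence $\PP\Psi^*=\PP\Psi^*\PP$. With $\Sigma:=Du-Du^T$, define
\begin{equation}\label{defT}
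\begin{gathered}
\mathsf g:=\frac{AA^T}{\det A}\circ\Psi^{-1},\qquad
\widetilde\Sigma:=(A^{-T}\Sigma A^T)\circ\Psi^{-1},\\
T(w):=\PP\,\widetilde\Sigma\,\big[\Id+(\Id-\PP)(\mathsf g-\Id)\big]^{-1}\PP .
\end{gathered}
\end{equation}
For $w,w'$ small in $C^2$ we have $\|T(w)-T(w')\|\le C\|w-w'\|_{C^1}$.

\begin{lemma}\label{lem:conj}
For all smooth vector fields $a,c$,
\begin{align}
\mT(c\circ\Psi)&=(Lc)\circ\Psi+\mF_2\cdot(\nabla c)\circ\Psi,\label{conj1}\\
\|\mL_1\PP\Psi^*a-\PP\Psi^*(L+T(w))a\|&\le C\|\mF_2\|_{C^1}\|a\|_{H^1}.\label{conj2}
\end{align}
\end{lemma}

\begin{proof}
The functions $y_i:=x_i+\beta_i$ satisfy $\mT y_i=\zeta_i+\mF_{2,i}$, which gives \eqref{conj1}. Let $\mathfrak Lv:=\mT v+Du^Tv$. Then $\mL_1=\PP(\mathfrak L+\Sigma)$ and $\mathfrak L\nabla\phi=\nabla\mT\phi$, and $\mathfrak L$ preserves the closed fields. Since $\Psi^*a=\sum_i(a_i\circ\Psi)\nabla y_i$,
\[
\mathfrak L\Psi^*a=\Psi^*La+\sum_i\Big[\big(\mF_2\cdot(\nabla a_i)\circ\Psi\big)\nabla y_i+(a_i\circ\Psi)\nabla\mF_{2,i}\Big].
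\]
As $\PP\mathfrak L\PP=\PP\mathfrak L$, it remains to show that $\PP\Sigma\PP\Psi^*a=\PP\Psi^*T(w)a$. Write $\PP\Psi^*a=\Psi^*a'$. The field $a-a'$ is closed, so $\PP a'=\PP a$. The field $\Psi^*a'$ is orthogonal to the closed fields, which after a change of variables reads $(\Id-\PP)\mathsf ga'=0$. Adding the two relations,
\[
[\Id+(\Id-\PP)(\mathsf g-\Id)]a'=\PP a .
\]
Since $\Sigma\Psi^*a'=\Psi^*\widetilde\Sigma a'$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:class}
Let $w$ depend on $\zeta\in Q$, with $\epsilon:=\|w\|_{C^{3s+2}(Q\times\T^\tn)}$ small. Then $T=T(w)$ is $\Gamma$-invariant, and its rows and columns with $j=0$ vanish. For $|\alpha|\le s$ and $e\in\Z^\tn$, $|e|=1$,
\[
|\pa^\alpha_\zeta T_{xy}|+\la j_y\ra\,|T_{x+e,y+e}-T_{xy}|\le C\epsilon\la k_x-k_y\ra^{-2s}.
\]
\end{lemma}

\begin{proof}
On $\Gamma$-invariant matrices indexed by $X^0$ consider the norm
\[
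\sup_{x,y}\la k_x-k_y\ra^{2s+1}|B_{xy}|_Q+\sup_{x,y,e}\la j_y\ra\la k_x-k_y\ra^{2s}|B_{x+e,y+e}-B_{xy}|_Q .
\]
It is submultiplicative up to a constant, by the discrete Leibniz rule and the inequality $\la j_y\ra\le2\la j_z\ra\la k_z-k_y\ra$. The norm of $\PP$ is finite, because its symbol is smooth and homogeneous of degree zero in $j\neq0$. The multiplications by $\mathsf g-\Id$ and $\widetilde\Sigma$ are invariant under all translations and have norm at most $C\epsilon$. We conclude by a Neumann series in \eqref{defT}.
\end{proof}

\subsection{The approximate inverse}

The following proposition is proved in Sections \ref{sec:blocks}--\ref{sec:meas}. It uses no structure of the Euler equation other than Lemma \ref{lem:class}.

\begin{proposition}\label{prop:inv}
There exist $s,\mu\in\mathbb N$, depending only on $\nu,d,\tau$, such that the following holds for every sufficiently large $N_0$. Let $\om\in DC(N_0^{-1},\tau)$ and let $Q$ be any unit cube. Let $T(\zeta)$, $\zeta\in Q$, be $\Gamma$-invariant matrices indexed by $X$, extended by zero to $X^0$. Assume that, for $|\alpha|\le s$ and $|e|=1$,
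\begin{equation}\label{hypT}
|\pa_\zeta^\alpha T_{xy}|+\la j_y\ra\,|T_{x+e,y+e}-T_{xy}|\le N_0^{-s}\la k_x-k_y\ra^{-2s}.
\end{equation}
Then there is a subset $\mO$ of
\[
\mD:=\{\zeta\in Q:|\lm\cdot k|\ge N_0^{-1}|k|^{-\tau}\ \ \forall k\in\Z^\tn\setminus\{0\}\},
\]
with $|Q\setminus\mO|\le CN_0^{-1}$, such that for $\zeta\in\mO$ and $R\ge N_0^2$ there is a linear map
\begin{equation}\label{GR}
G_R:\Pi_R\ell^2(X)\to\Pi_{4R}\ell^2(X),\qquad\|G_R\|\le R^\mu,\qquad\|(L+T)G_R-\Id\|\le R^{-1}.
\end{equation}
\end{proposition}

We now transfer \eqref{GR} to $\mL$. Set $\mu_1:=\mu+\tau+3$.

\begin{lemma}\label{lem:appinv}
Let $N$ be large, and assume $|\lm\cdot k|\ge N^{-1}|k|^{-\tau}$ for all $k\ne0$. Let $w\in\mH_N$ and $\bar w$ be real and small in $C^{\tn+2}$. Assume that $L+T(\bar w)$ admits maps as in \eqref{GR} for all $R\ge N$, and that
\begin{equation}\label{close}
\|w-\bar w\|_{C^1}+\|\mF_2(w)\|_{C^1}\le N^{-2\mu_1}.
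\end{equation}
Then the linearized operator $\mL$ at $w$ admits a linear map
\begin{equation}\label{G}
G:\mH_{2N}\to\mH_{N\log^9N},\qquad\|G\|\le N^{\mu_1},\qquad\|\mL G-\Id\|\le N^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta$ has degree at most $N$ and is small in $C^{\tn+2}$, its derivatives are small on the complex strip of width $1/N$. Let $N\le R\le N^2$. By the contraction principle, $\Psi^{\pm1}$ are holomorphic on the strip of width $1/(2R)$ and map it into the strip of width $1/R$. So, if $\phi$ has degree at most $R$, the Fourier coefficients of $\phi\circ\Psi^{\pm1}$ and $(\Psi^*)^{\pm1}\phi$ are bounded by $CR^{\tn}e^{-|k|/2R}\|\phi\|$. Truncating these functions at degree $R\log^2N$ thus produces an error in $H^1$ smaller than any fixed power of $N^{-1}$ times $\|\phi\|$. We call such errors negligible.

Let $g=(g_1,g_2)\in\mH_{2N}$, $\|g\|=1$. All the operations below are linear in $g$. Put $R_1:=2N\log^2N$ and
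\[
a:={\rm Re}\,G_{R_1}\Pi_{R_1}\PP(\Psi^*)^{-1}g_1,\qquad v:=\PP\Psi^*a .
\]
Then $\|a\|\le N^{\mu+1/4}$. By \eqref{conj2}, \eqref{GR}, \eqref{close} and the Lipschitz bound on $T$, we have $\|\mL_1v-g_1\|\le CN^{-1}$. Let $R_2:=4R_1\log^2N+N$ and $v':=\Pi_{R_2}v$. Since $L$ commutes with the truncation,
\[
\mL_1v'-g_1=\Pi_{R_2}(\mL_1v-g_1)+[\mL_1-L,\Pi_{R_2}]v .
\]
The commutator vanishes on functions of degree at most $R_2-N$, so the last term is negligible, uniformly in $\lm$.

The function $g_3:=g_2-Av'$ has degree at most $R_2+N$. It has zero average because $v'=\PP v'$. Let $R_3:=(R_2+N)\log^2N$ and $\bar c:=\la g_3\circ\Psi^{-1}\ra$, and define
\[
c:=L^{-1}\big(\Pi_{R_3}(g_3\circ\Psi^{-1})-\bar c\big),\qquad b:=c\circ\Psi .
\]
Then $\|c\|\le N^{\mu+\tau+3/2}$. By \eqref{conj1} and \eqref{close}, $\|\mT b-g_3+\bar c\|\le CN^{-1}$. Both $\mT b$ and $g_3$ have zero average, hence $|\bar c|\le CN^{-1}$. Let $b'$ be the truncation of $b-\la b\ra$ at degree $R_3\log^2N+N\le N\log^9N$. The commutator argument gives $\|\mT b'-g_3\|\le CN^{-1}$, and we set $Gg:=(v',b')$.
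\end{proof}

\section{Reduction to blocks of bounded size}\label{sec:blocks}

In Sections \ref{sec:blocks}--\ref{sec:meas} we assume the hypotheses of Proposition \ref{prop:inv} and write $H:=\Lambda+T$. We fix the constants
\begin{equation}\label{const}
\begin{gathered}
K:=d^4+1,\qquad\sigma_1:=2\tau+4,\qquad\sigma_2:=\sigma_1+\tn+1,\qquad\sigma_3:=\sigma_2K^2+1,\\
r:=\sigma_3+K^2,\qquad\kappa:=\sigma_3+3,\qquad\sigma:=\kappa d(K+1)+3\nu K+3,\\
t:=3^{r+1}\big(\sigma+\sigma_3+\kappa(K^2+1)\big),
\end{gathered}
\end{equation}
and the scales
\begin{equation}\label{scales}
\begin{gathered}
N_{n+1}:=N_n^\chi,\qquad\delta_n:=N_n^{-t},\qquad M_n:=\delta_n^{-4K^3},\qquad J_n:=N_{n+1}^\kappa,\\
\gamma_n:=2K\delta_{n+1},\qquad\eta_n:=N_n^{-s/2},\qquad\hat\eta_n:=\eta_n^{1/(2K)}.
\end{gathered}
\end{equation}
We let $\rho_0:=1$ and, for $n\ge1$, we let $\rho_n$ be the largest power of $2$ not exceeding $M_n^{-3}$.

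The remaining constants are chosen in the order $\chi$, $s$, $N_0$. We take $\chi\ge t+2$ and $s>r+\tn$ so large that
\begin{equation}\label{hier}
(N_nM_n/\rho_n)^{C_1}\le N_{n+1},\qquad\hat\eta_n\le M_{n+2}^{-3},
\end{equation}
where $C_1=C_1(\nu,d,\tau)$ exceeds all the fixed powers of $N_n,M_n,\rho_n^{-1}$ that occur below. Those powers do not depend on $\chi$ or $s$. Multiplicative constants are absorbed by taking $N_0$ large. When $n$ is fixed we omit it, and we write $+$ for $n+1$.

\begin{definition}\label{def:nf}
A \emph{normal form of order $n$} on $W$ consists of a $\Gamma$-invariant partition of $X$ into \emph{blocks} $B$, and of matrices $U$, $P$, $D=\bigoplus_BD_B$ depending on $\zeta\in W$, with the following properties.
\begin{itemize}
\item[$(a)$] The matrices $U$, $P$, $D-\Lambda$ are $\Gamma$-invariant, and $HU=U(D+P)$.
\item[$(b)$] Each block has at most $K$ sites and diameter at most $KN_n$. For every $y\in B$, the entries of $D_B-\ii(\lm\cdot k_y)\Id$ have $|\cdot|_W\le M_n$.
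\item[$(c)$] $\|U^{\pm1}\|_{N_n,W}\le M_n$ and $\|P\|_{N_n,W}\le\eta_n$.
\end{itemize}
An \emph{$m$-cluster} centred at $k_0$, at a point $\zeta$, is a family of $m$ eigenvalues of matrices $D_B(\zeta)$ with $B\subset\mB(k_0,2KN_{n+1})$, counted with multiplicity, which lie in a disc of radius $K\delta_{n+1}$.
\end{definition}

Identities involving $\Lambda$ are meant entry by entry; the sums converge absolutely by $(c)$. Translating a block by $k\in\Gamma$ adds $\ii\lm\cdot k$ to its eigenvalues. Since $\Gamma$ acts freely on the blocks, any choice made on representatives extends to all blocks in an equivariant way, and we always make choices in this manner. By \eqref{hypT}, there is a normal form of order $0$ on $Q$, with $U=\Id$, $D=\Lambda$, $P=T$ and blocks of one site.

\begin{lemma}\label{lem:step}
Consider a normal form of order $n$ on a cube $W$ of side $\rho_n$. Let $W_+\subset W$ be a cube of side $\rho_{n+1}$, and assume that there is no $(K+1)$-cluster at some $\zeta_0\in W_+$. Then there is a normal form of order $n+1$ on $W_+$ with the following properties.

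$(i)$ If $m\le K$ and there is no $(m+1)$-cluster centred at $k_y$ at $\zeta_0$, the new block containing $y$ has at most $m$ sites.

$(ii)$ For each $\zeta\in W_+$ there is an equivariant bijection between the eigenvalues of the old blocks and those of the new blocks. It moves each eigenvalue by at most $\hat\eta_n$, and it sends the eigenvalues of $B$ to eigenvalues of new blocks which meet $B$.

The same holds with $X,\Gamma$ replaced by $X^0,\Z^\tn$ and $W=W_+=\{\zeta_0\}$.
\end{lemma}

\begin{proof}
We treat the case of cubes. The case of a point is the same, with $\Delta=0$ and $V=V(\zeta_0)$ below. Let $\Theta:=M_+^{1/2}$, so that $\rho_+,\eta\le\Theta^{-6}$.

\smallskip\noindent
{\sc Step 1: the new blocks.} Enumerate the eigenvalues of $D_B(\zeta_0)$ as $(E_y)_{y\in B}$. Join two sites $x,y$ when $|x-y|\le N_+$ and $|E_x-E_y|\le\delta_+$. A connected set of $m+1\le K+1$ sites containing $y$ gives an $(m+1)$-cluster centred at $k_y$. So the connected components have at most $K$ sites and diameter at most $KN_+$, and they satisfy $(i)$. They are the new blocks. We call \emph{cells} the intersections of an old block with a new one.

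Different cells of an old block $B$ carry eigenvalues at distance more than $\delta_+$. Put $D_B(\zeta_0)$ in Schur form, with the eigenvalues grouped by cells, and remove the entries coupling different cells by at most $K-1$ applications of Lemma \ref{lem:mat}$(i)$. We obtain a constant matrix $S=\bigoplus_BS_B$, with $\|S^{\pm1}\|_{N,W_+}\le C\Theta$, such that $D^\circ:=S^{-1}D(\zeta_0)S$ is a direct sum over cells. On each cell, $D^\circ$ is triangular, with diagonal entries $E_y$ and other entries at most $CM$.

Let $\Delta:=\Lambda(\zeta)-\Lambda(\zeta_0)$ and $V:=D-\Lambda$. Then
\[
S^{-1}(D+P)S=D^\circ+\Delta+P_1,\qquad P_1:=S^{-1}\big([\Delta,S]+(V-V(\zeta_0))S+PS\big).
\]
By \eqref{freeze} and \eqref{hier},
\[
\|P_1\|_{N,W_+}\le C\Theta^2(\rho_+N+M\rho_+/\rho+\eta)\le\Theta^{-3}.
\]

\smallskip\noindent
{\sc Step 2: the homological equation.} Split a matrix $Y$ as $Y^{\rm res}+Y^{\rm near}+Y^{\rm far}$ according to pairs of cells. The first term collects the pairs in the same new block, the second the other pairs at distance at most $N_+/2$, and the third the rest. The two cells of a near pair have spectra at distance more than $\delta_+$. On such a pair, the map $F\mapsto[D^\circ,F]$ has an inverse of norm at most $\Theta$, by Lemma \ref{lem:mat}$(i)$, while $F\mapsto[\Delta,F]$ has norm at most $C\rho_+N_+\ll\Theta^{-1}$. Cells have diameter at most $KN$. Hence the equation
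\[
[D^\circ+\Delta,F]=-Y^{\rm near}
\]
has a unique solution $F=F(Y)$ supported on near pairs, and $\|F(Y)\|_{N,W_+}\le C\Theta\|Y\|_{N,W_+}$. The map
\begin{equation}\label{fix}
Y\mapsto P_1+P_1F(Y)-F(Y)Y^{\rm res}
\end{equation}
is therefore a contraction of the ball $\|Y\|_{N,W_+}\le2\Theta^{-3}$, and its fixed point is a $2$-Lipschitz function of $P_1$. At the fixed point,
\[
(D^\circ+\Delta+P_1)(\Id+F)=(\Id+F)(D^\circ+\Delta+Y^{\rm res})+Y^{\rm far}.
\]
We define
\[
U_+:=US(\Id+F),\qquad D_+:=D^\circ+\Delta+Y^{\rm res},\qquad P_+:=(\Id+F)^{-1}Y^{\rm far}.
\]
Property $(a)$ is clear. For $(c)$, we have $\|U_+^{\pm1}\|_{N_+,W_+}\le CM\Theta\le M_+$ and, by \eqref{tail}, $\|P_+\|_{N_+,W_+}\le C(N/N_+)^s\le\eta_+$. If $x,y$ lie in the same new block, then $|E_x-E_y|\le K\delta_+$ and $|E_y-\ii\lm(\zeta_0)\cdot k_y|\le KM$. This gives $(b)$, with the bound $CM\le M_+$.

\smallskip\noindent
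{\sc Step 3: the eigenvalues.} Let $Y_0$ be the fixed point obtained when $P$ is replaced by $0$ in $P_1$. In that case \eqref{fix} preserves the matrices which are direct sums over the old blocks. Thus $Y_0$ and $F(Y_0)$ are such sums, and $Y_0^{\rm far}=0$. It follows that $D^\circ+\Delta+Y_0^{\rm res}$ is a direct sum over cells, and that on each old block it is conjugate to $D_B(\zeta)$. It differs from $D_+$ by at most $C\Theta^2\eta$. Lemma \ref{lem:mat}$(ii)$, applied on each new block, gives $(ii)$, because $CM(\Theta^2\eta)^{1/K}\le\hat\eta$.
\end{proof}

\section{Resonances at high space frequencies}\label{sec:high}

Throughout this section we fix a normal form of order $n$ on a cube $W$ of side $\rho_n$.

\subsection{Comparison with a translation invariant operator}

\begin{lemma}\label{lem:comp}
Let $k_0=(\ell_0,j_0)$ with $|j_0|\ge J_n/2$. Let $\zeta\in W$ satisfy
\begin{equation}\label{dioph}
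|\lm\cdot k|\ge\tfrac12N_0^{-1}|k|^{-\tau}\qquad\text{for }0<|k|\le6N_+^2 .
\end{equation}
There exist $e_1,\dots,e_d\in\C$ such that the following holds whenever $N_+\le R\le N_+^2$ and $N_+^{-\sigma_2}\le\theta\le N_+^{-2\tau-2}$. Consider the eigenvalues, with multiplicity, of the matrices $D_B(\zeta)$ with $B\subset\mB(k_0,R)$.

$(i)$ Each of them is within $2\theta$ of $e_b+\ii\lm\cdot k$, for some $b$ and some $k$ with $|k-k_0|\le3R$.

$(ii)$ At most $d$ of them lie in any disc of radius $\theta$.
\end{lemma}

\begin{proof}
Let $T^0$ be the $\Z^\tn$-invariant matrix on $X^0$ whose columns of frequency $k_0$ are those of $T(\zeta)$. We claim that $H^0:=\Lambda+T^0$ has a $\Z^\tn$-invariant normal form of order $n$ at the point $\zeta$. In such a normal form, of any order $n'$, the eigenvalue attached to the site $(k,b)$ has the form $e_b+\ii\lm\cdot k$. Among $d+1$ eigenvalues, two have the same $b$. By \eqref{dioph} and $t\ge\tau+2$, there is no $(d+1)$-cluster if $n'<n$, and Lemma \ref{lem:step} applies. This proves the claim and defines $U^0,D^0,P^0$ and $e_1,\dots,e_d$.

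Take $m\le d+1$ of the eigenvalues in the statement, lying in a disc $\{|z-E|\le\theta\}$. We show that
\begin{equation}\label{count}
\#\{(k,b):|k-k_0|\le3R,\ |e_b+\ii\lm\cdot k-E|\le2\theta\}\ge m .
\end{equation}
For $m=1$ this is $(i)$. By \eqref{dioph} the left side is at most $d$, so $(ii)$ follows as well.

Using Schur bases in the blocks, we find an isometry $\mathcal J:\C^m\to\ell^2(X)$, with range supported in $\mB(k_0,R)$, such that $D\mathcal J=\mathcal JA$. Here the $m\times m$ matrix $A$ has the chosen eigenvalues and $\|A-E\|\le CM$. Put $Y:=(U^0)^{-1}U\mathcal J$. Then $\|Yv\|\ge M^{-2}\|v\|$ for all $v$, and
\[
D^0Y-YA=(U^0)^{-1}\big(UP+(T^0-T)U\big)\mathcal J-P^0Y .
\]
By \eqref{hypT}, the restriction of $T^0-T$ to the columns in $\mB(k_0,2R)$ has norm at most $CR/|j_0|$. By \eqref{tail}, the parts of $U\mathcal J$ and of $Y$ outside this ball have norm at most $M^2(N/R)^s\le M^2\eta$. Hence
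\[
\|D^0Y-YA\|\le CM^2(\eta+R/|j_0|)\le CM^2N_+^{2-\kappa}.
\]
Each block of $D^0$ which meets $\mB(k_0,2R)$ is contained in $\mB(k_0,3R)$. Put it in upper triangular form by a unitary matrix, listing first the eigenvalues in $\{|z-E|\le2\theta\}$. Let $D''$ be the lower right corner, which carries the other eigenvalues, and let $Y''$ consist of the corresponding rows of $Y$. Then $D''Y''-Y''A$ consists of the same rows of $D^0Y-YA$. Apply Lemma \ref{lem:mat}$(i)$ and sum over the blocks in the Hilbert-Schmidt norm. All these rows together have norm at most
\[
C(M/\theta)^{K^2}M^2N_+^{2-\kappa}\le N_+^{-1}.
\]
So $Y$ is within $2N_+^{-1}<M^{-2}$ of a matrix whose rank is at most the left side of \eqref{count}. That matrix is injective, and \eqref{count} follows.
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{lem:trans}
Assume that the blocks which meet $\{|j|\ge J_n/2\}$ have at most $d$ sites. Let $B_0,\dots,B_K$ be blocks contained in $\{|\ell|\le N_+,\ |j|\le2J_{n+1}\}$, with $B_0\subset\{|j|\ge J_n-N_+\}$. Assume that no $\Gamma$-orbit of blocks occurs in this list more times than its blocks have sites. Let $\delta:=2\gamma_{n+1}$. For all $z_0,\dots,z_K\in\C$, each of the sets
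\begin{gather*}
\{\zeta\in W\cap\mD:{\rm dist}(z_0,\spec D_{B_0})\le\delta\},\\
\{\zeta\in W\cap\mD:{\rm dist}(z_i,\spec D_{B_i}-\spec D_{B_0})\le\delta\ \text{ for }i=1,\dots,K\}
\end{gather*}
has measure at most $N_{n+2}^{-\sigma-1}$.
\end{lemma}

\begin{proof}
We consider the second set, which we may assume nonempty. Let $k_i=(\ell_i,j_i)$ be the frequency of a site of $B_i$, and define
\[
\Phi_i(\zeta):=\det\big(D_{B_i}\otimes\Id-\Id\otimes D_{B_0}-z_i\big)=\prod(E-E'-z_i),
\]
where $E,E'$ run over the eigenvalues of $D_{B_i},D_{B_0}$. With $m:=\#B_i\cdot\#B_0\le K^2$ and $\xi:=\ii\lm\cdot(k_i-k_0)-z_i$, Definition \ref{def:nf}$(b)$ gives
\begin{equation}\label{poly}
\Phi_i=\xi^m+\sum_{a<m}c_a\xi^a,\qquad|c_a|_W\le CM^{K^2}.
\end{equation}
On our set we have $|\xi|\le CM$ and $|\Phi_i|\le\delta N_+$. Therefore $\|\Phi_i\|_{C^{r+1}(W)}\le\Xi:=J_{n+1}^{K^2+1}$. We claim that, at every point $\zeta$ of the set,
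\begin{equation}\label{jet}
\max_{1\le i\le K}\ \max_{|\alpha|\le r}|\pa_\zeta^\alpha\Phi_i(\zeta)|\ge N_+^{-\sigma_3}.
\end{equation}
By the choice of $t$, we have $N_+^{-\sigma_3}/\Xi>\delta^{3^{-r}}$. So Lemma \ref{lem:sublevel}, applied to the functions $\Phi_i/\Xi$, bounds the measure by $C\delta^{3^{-r}}\le N_{n+2}^{-\sigma-1}$. It remains to prove \eqref{jet}.

\smallskip\noindent
{\sc Case 1: $v:=|j_i-j_0|\ge N_+$ for some $i$.} Differentiate \eqref{poly} $m$ times in a coordinate direction where $j_i-j_0$ has modulus $v$. The result has modulus at least $v^m-Cv^{m-1}(M/\rho)^{2K^2}\ge1$. The same computation, for $\det(D_{B_0}-z_0)$, treats the first set in the statement.

\smallskip\noindent
{\sc Case 2: $|j_i-j_0|<N_+$ for all $i$.} Now all the blocks $B_i$ lie in $\mB(k_0,3N_+)$ and have at most $d$ sites, and $\|\Phi_i\|_{C^{r+1}(W)}\le N_+^{K^2+1}$. Suppose that \eqref{jet} fails at $\zeta\in\mD$. Let $W_*\subset W$ be a cube of side $\rho_*:=N_+^{-\sigma_1}$ containing $\zeta$, and let $\theta:=N_+^{-\sigma_2}$. By Taylor's formula, $|\Phi_i|\le CN_+^{-\sigma_3}\le\theta^{K^2}$ on $W_*$ for all $i$. Moreover \eqref{dioph} holds on $W_*$.

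Fix $\zeta'\in W_*$ and put $\lm':=(\om,\zeta')$. For each $i\geq1$ there are $E_i\in\spec D_{B_i}(\zeta')$ and $E_i'\in\spec D_{B_0}(\zeta')$ with
\[
|E_i-E'_i-z_i|\le\theta .
\]
The blocks $B_1,\dots,B_K$ belong to at least $K/d$ orbits, and $E_i'$ takes at most $d$ values. So we can select at least $K/d^2$ indices whose blocks lie in distinct orbits and which have the same $E'_i$. By Lemma \ref{lem:comp}$(i)$, for each of them
\[
|E_i-e_{b_i}-\ii\lm'\cdot k'_i|\le2\theta,\qquad k_i'=(\ell_i',j_i'),\quad|k_i'-k_0|\le9N_+ .
\]
At most $d$ selected indices have the same pair $(j_i',b_i)$. Otherwise, translating each $B_i$ by $(\ell_0-\ell'_i,0)$, we would obtain $d+1$ distinct blocks in $\mB(k_0,12N_+)$ with eigenvalues in one disc of radius $2\theta$, against Lemma \ref{lem:comp}$(ii)$. Hence there are at least $K/d^3>d$ distinct pairs $(j_i',b_i)$. Two selected indices $i,i'$ thus have $b_i=b_{i'}$ and $j_i'\ne j'_{i'}$. Subtracting the corresponding inequalities, we get
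\[
|\ii\lm'\cdot k-(z_i-z_{i'})|\le6\theta\qquad\text{for some }k=(\ell,j),\quad j\ne0,\quad|k|\le18N_+ .
\]
Since $\zeta'$ is arbitrary, $W_*$ is covered by $CN_+^\tn$ slabs of width $C\theta$. These fill a proportion at most $CN_+^\tn\theta/\rho_*=CN_+^{-1}$ of $W_*$, a contradiction.
\end{proof}

\section{Measure estimate and inversion}\label{sec:meas}

In this section we prove Proposition \ref{prop:inv}.

\subsection{The non-resonance conditions}

We construct sets $\mD=\mO_0\supset\mO_1\supset\dots$ with the following properties.

\begin{itemize}
\item[${\bf(S1)}_n$] Each dyadic cube of side $\rho_n$ which meets $\mO_n$ carries a normal form of order $n$. If $n\ge1$, its blocks which meet $\{|j|\ge J_{n-1}/2\}$ have at most $d$ sites.

\item[${\bf(S2)}_n$] For $\zeta\in\mO_n$, the eigenvalues of the blocks are labelled, equivariantly and with multiplicity, as $E^n_x(\zeta)$, $x\in X$. The block which carries $E^n_x(\zeta)$ lies in $\mB(k_x,2KN_n)$. Moreover $E^0_x=\ii\lm\cdot k_x$ and, for $n\geq1$, $|E_x^n-E_x^{n-1}|\le\hat\eta_{n-1}$.
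\end{itemize}

The block which carries a given label may depend on $\zeta$. No regularity of the labelling is needed, since we use outer measure.

A \emph{test} $\mathbf x$ is either a single site $x_0\in X$ or a tuple $(x_0,\dots,x_K)$ of distinct sites of $X$, where $\ell_{x_i}=0$ and $|j_{x_i}|\le|j_{x_0}|$ for all $i$. It is \emph{active} at order $n$ if $|j_{x_0}|\le J_n$. In the two cases we set, respectively,
\[
g^n_{\mathbf x}:=E^n_{x_0}\in\C,\qquad g^n_{\mathbf x}:=(E^n_{x_i}-E^n_{x_0})_{i=1,\dots,K}\in\C^K .
\]
Assume ${\bf(S1)}_n$ and ${\bf(S2)}_n$, which hold for $n=0$. We define $\mO_{n+1}$ as the set of $\zeta\in\mO_n$ such that, for every active test,
\begin{equation}\label{mel}
|g^n_{\mathbf x}(\zeta)-z|>\gamma_n\quad\text{for all $z$ with components in }\{\ii\om\cdot\ell:|\ell|\le N_{n+1}^3\}.
\end{equation}

Let $\zeta_0\in\mO_{n+1}$. If $|j_0|\ge J_n/2$, there is no $(d+1)$-cluster centred at $k_0$, by Lemma \ref{lem:comp}$(ii)$. Suppose that there is a $(K+1)$-cluster centred at $k_0$ with $|j_0|<J_n/2$. Its labels lie in $\mB(k_0,3KN_{n+1})$. They belong to distinct $\Gamma$-orbits, because $|\om\cdot\ell|>\gamma_n$ for $0<|\ell|\le6KN_{n+1}$. After translation to $\ell=0$ and reordering, they form an active test which violates \eqref{mel}.

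So there is no $(K+1)$-cluster at $\zeta_0$. We apply Lemma \ref{lem:step} on each dyadic cube of side $\rho_{n+1}$ which meets $\mO_{n+1}$, and we transport the labels by Lemma \ref{lem:step}$(ii)$. This gives ${\bf(S1)}_{n+1}$ and ${\bf(S2)}_{n+1}$. We put $\mO:=\bigcap_n\mO_n$.

\subsection{The measure of the excluded set}

\begin{lemma}\label{lem:AC}
Let $\mathbf x$ be a test, and let $n_0$ be the first order at which it is active. There are sets $\mathcal E_n$, $n\ge n_0$, with $|\mathcal E_n|\le N_{n+1}^{2-\sigma}$, such that the sets $\mO'_n:=\mO_n\setminus\bigcup_{n_0\le n'<n}\mathcal E_{n'}$ satisfy
\begin{equation}\label{AC}
\sup_z\big|\{\zeta\in\mO'_n:|g^n_{\mathbf x}(\zeta)-z|\le\gamma_n\}\big|\le N_{n+1}^{-\sigma}\qquad\forall n\ge n_0 .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\mathbf x$.

\smallskip\noindent
{\sc The case $n=n_0$.} If $n_0=0$, some component of $g^0$ equals $\ii\zeta\cdot j$ with $j\ne0$, because $K+1>d$. The measure in \eqref{AC} is then at most $C\gamma_0$. If $n_0=n'+1$, then $J_{n'}<|j_{x_0}|\le J_{n'+1}$ and $|g^{n_0}-g^{n'}|\le\gamma_{n_0}$. There are at most $N_{n'+1}$ choices for a cube of side $\rho_{n'}$ and for the blocks of order $n'$ which carry the labels of the test. An orbit of blocks with $m$ sites carries exactly $m$ orbits of labels, so each choice that occurs satisfies the hypotheses of Lemma \ref{lem:trans} at order $n'$. Summing over the choices gives \eqref{AC}.

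\smallskip\noindent
{\sc The induction step.} Divide each cube of side $\rho_n$ into at most $(2N_n)^d$ cubes of side at most $\rho_n/N_n$. On each of them, replace the matrices $D_B$ by their Taylor polynomials of degree $s-1$. The error is at most $CM_nN_n^{-s}\le\eta_n$, so by Lemma \ref{lem:mat}$(ii)$ the eigenvalues move by at most $\hat\eta_n$. Ordered lexicographically, the eigenvalues of the polynomial matrices are semialgebraic functions, of complexity bounded in terms of $d$ and $s$.

Consider all choices of a small cube, of the blocks which carry the labels, and of their ordered eigenvalues. We obtain at most $N_{n+1}$ semialgebraic functions $h$ of bounded complexity, each defined on a cube. To every $\zeta\in\mO_n$ we can assign one of them so that
\[
|g^n(\zeta)-h(\zeta)|\le2\hat\eta_n .
\]

Apply Lemma \ref{lem:semi} to each $h$, with $\gamma=\gamma_n/2$. Let $\mathcal E_n$ be the set of $\zeta\in\mO_n'$ which do not lie in the steep set of the function assigned to them. For the points assigned to $h$ in one flat set of $h$, the value $g^n(\zeta)$ is within $\gamma_n$ of a fixed vector. Hence \eqref{AC} gives $|\mathcal E_n|\le CN_{n+1}^{1-\sigma}$.

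If $\zeta\in\mO'_{n+1}$ and $|g^{n+1}(\zeta)-z|\le\gamma_{n+1}$, then $\zeta$ lies in the steep set of its function $h$, and $|h(\zeta)-z|\le\gamma_{n+1}+4\hat\eta_n\le2\gamma_{n+1}$. The set of these $\zeta$ has measure at most
\[
CN_{n+1}\frac{\gamma_{n+1}}{\gamma_n}=CN_{n+1}^{t+1}N_{n+2}^{-t}\le N_{n+2}^{1-t}\le N_{n+2}^{-\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[{\sc Proof of Proposition \ref{prop:inv}}]
Since $\tau>\tn$ and $\om\in DC(N_0^{-1},\tau)$, we have $|Q\setminus\mD|\le CN_0^{-1}$. At order $n$ there are at most $CJ_n^{d(K+1)}$ active tests, and at most $CN_{n+1}^{3\nu K}$ vectors $z$ in \eqref{mel}. A point of $\mD\setminus\mO$ belongs, for some $n$ and some test active at order $n$, either to $\mathcal E_n$ or to one of the sets in \eqref{AC} with such a $z$. By Lemma \ref{lem:AC} and the choice of $\sigma$,
\[
|\mD\setminus\mO|\le C\sum_{n\ge0}N_{n+1}^{\kappa d(K+1)+3\nu K+2-\sigma}\le N_0^{-1}.
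\]

Now let $\zeta\in\mO$ and $N_n^2\le R<N_{n+1}^2$. Use the normal form of order $n$, and let $\Pi$ be the projection on the blocks which meet $\mB(0,2R)$. The labels of their eigenvalues lie in $\mB(0,3R)$. By \eqref{mel} for single sites, these eigenvalues have modulus larger than $\delta_{n+1}$. So $\|D^{-1}\Pi\|\le M_{n+1}$, by Lemma \ref{lem:mat}$(i)$ with $A_2=0$.

For $g=\Pi_Rg$ with $\|g\|=1$, put $h:=UD^{-1}\Pi U^{-1}g$. Then $\|h\|\le M_{n+1}^2\le R^\mu$ with $\mu:=\lceil8K^3t\chi\rceil$, and
\[
Hh-g=U(\Pi-\Id)U^{-1}g+UPD^{-1}\Pi U^{-1}g .
\]
By \eqref{tail} and $(N_n/R)^s\le\eta_n$, the three vectors $Hh-g$, $(\Id-\Pi_{3R})h$ and $(\Id-\Pi_{4R})T\Pi_{3R}h$ have norm at most $CM_{n+1}^2\eta_n\le N_{n+1}^{-3}$. We set $G_Rg:=\Pi_{4R}h$. Then
\[
HG_Rg-g=\Pi_{4R}(Hh-g)+[T,\Pi_{4R}]h
\]
has norm at most $CN_{n+1}^{-3}\le R^{-1}$.
\end{proof}

\section{The Nash-Moser iteration}\label{sec:NM}

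With $s,\mu_1$ as in Section \ref{sec:lin}, we fix
\[
s_1:=\max\{3s+2,\ \bar s+\tau+\tn+3\},\qquad\mu_2:=(\mu_1+5)s_1+\mu_1+\tn+1,\qquad\ta:=2\mu_2+s .
\]
Given a large $\tN_0$, let $\tN_{n+1}:=\tN_n\log^9\tN_n$, and let $\varrho_n$ be the largest power of $2$ not exceeding $\tN_n^{-\mu_1-3}$. We denote by $\mF^{(n)}$ the map \eqref{defF} with $f$ replaced by $\Pi_{\tN_n}f$. It sends $\mH_{\tN_n}$ into $\mH_{2\tN_n}$.

In this section $|\cdot|_W$ is the norm in \eqref{normW} for $L^2$-valued functions, with $s_1$ in place of $s$. We write $\|w\|_*$ for the supremum of all mixed derivatives of $w$ of order at most $s_1$ in $\zeta$ and at most $s_1$ in $(\ph,x)$.

\begin{proposition}[Nash-Moser]\label{prop:NM}
Let $\tN_0$ be large, $\epsilon\in(0,1]$, $\om\in DC(\tN_0^{-1/2},\tau)$, and let $Q$ be a unit cube. Let $f$ have zero average in $x$, and let $w_0\in C^{s_1}(Q,\mH_{\tN_0})$. Assume that
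\begin{equation}\label{start}
\|f\|_{H^{\ta+2}}\le\epsilon\tN_0,\qquad\|w_0\|_*+|\mF^{(0)}(w_0)|_Q\le\epsilon\tN_0^{-\ta}.
\end{equation}
Then, for all $\zeta\in Q$ outside a set of measure at most $C\tN_0^{-1/2}$, we have $|\lm\cdot k|\ge\tN_0^{-1/2}|k|^{-\tau}$ for $k\neq0$, and $\mF$ has a zero $w$ with $\|w\|_{C^{s_1}}\le\epsilon\tN_0^{-s}$. If $f\in H^{q'}$, $q'\ge\ta+2$, then $w\in H^{q'-\mu_1-2}$. If $f$ is odd and $w_0$ is a pair (even, odd), then so is $w$.
\end{proposition}

\begin{proof}
{\sc Step 1: the scheme.} We define inductively the \emph{live} dyadic cubes of side $\varrho_n$, and on each of them a function $w_n:W\to\mH_{\tN_n}$ such that
\begin{equation}\label{ind}
\te_n:=|\mF^{(n)}(w_n)|_W\le\epsilon\tN_n^{-\ta}.
\end{equation}
For $n=0$ all cubes are live. Let $W$ be live. Suppose that, at some $\zeta_0\in W$, the linearized operator at $w_n(\zeta_0)$ admits a map $G$ as in \eqref{G} with $N=\tN_n$. We then fix such a $G$, independent of $\zeta\in W$, and set
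\[
h_n:=-G\mF^{(n)}(w_n),\qquad w_{n+1}:=w_n+h_n .
\]
The subcubes of $W$ of side $\varrho_{n+1}$ are declared live. If there is no such $\zeta_0$, the iteration stops on $W$, and we put $h_{n'}:=0$ there for $n'\ge n$.

Let $\psi_W$ be a cut-off function supported in the interior of $W$ and equal to $1$ outside a layer of relative measure $C\tN_n^{-1}$, with $|\pa^\alpha\psi_W|\le C(\tN_n/\varrho_n)^{|\alpha|}$. Since $|h_n|_W\le\tN_n^{\mu_1}\te_n$ and $h_n$ has degree at most $\tN_{n+1}$,
\begin{equation}\label{hn}
\|h_n\|_*+\|\psi_Wh_n\|_*\le\tN_n^{\mu_2}\te_n\le\epsilon\tN_n^{-\mu_2-s}\quad\text{on }W .
\end{equation}
In particular $\|w_n\|_*\le\epsilon\tN_0^{-s}$ on live cubes. Therefore, on $\mH_{\tN_{n+1}}$, the operator $\mL$ differs from its value at $\zeta_0$ by at most $C\varrho_n\tN_{n+1}$ in the norm $|\cdot|_W$. As $\mF$ is quadratic, on every live subcube
\begin{equation}\label{rec}
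\begin{aligned}
\te_{n+1}&\le\big(\tN_n^{-1/2}+C\varrho_n\tN_{n+1}\tN_n^{\mu_1}+\tN_n^{2\mu_1+\tn+2}\te_n\big)\te_n+\|(\Id-\Pi_{\tN_n})f\|\\
&\le2\tN_n^{-1/2}\te_n+\|(\Id-\Pi_{\tN_n})f\|.
\end{aligned}
\end{equation}
By \eqref{start} the right side is at most $3\epsilon\tN_n^{-\ta-1/2}\le\epsilon\tN_{n+1}^{-\ta}$, which is \eqref{ind} at the step $n+1$.

\smallskip\noindent
{\sc Step 2: for most $\zeta$ the scheme does not stop.} Define on all of $Q$
\[
\bar w:=w_0+\sum_{n\ge0}\sum_W\psi_Wh_n ,
\]
where the inner sum runs over the live cubes of side $\varrho_n$. By \eqref{hn}, $\|\bar w\|_*\le\epsilon\tN_0^{-s}$. By Lemma \ref{lem:class}, the family $T(\bar w)$ satisfies \eqref{hypT} with $N_0:=\tN_0^{1/2}$. Let $\mO$ be the set given by Proposition \ref{prop:inv}. Remove from it all the layers where a cut-off differs from $1$; their total measure is at most $C\tN_0^{-1}$.

Let $\zeta$ be one of the remaining points, and suppose that its cube of side $\varrho_n$ is live. By \eqref{ind} and \eqref{hn},
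\[
\|\bar w(\zeta)-w_n(\zeta)\|_{C^1}+\|\mF_2(w_n(\zeta))\|_{C^1}\le C\tN_n^{-\mu_2-s}+\tN_n^{\tn+2-\ta}\le\tN_n^{-2\mu_1}.
\]
Lemma \ref{lem:appinv} provides a map $G$ at $\zeta_0=\zeta$, so the next cube containing $\zeta$ is live as well. By induction the scheme never stops at $\zeta$. Thus $w_n(\zeta)\to\bar w(\zeta)$ in $C^{s_1}$, and \eqref{ind} gives $\mF(\bar w(\zeta))=0$.

\smallskip\noindent
{\sc Step 3: regularity and parity.} Let $f\in H^{q'}$. For large $n$ we have $(\tN_{n+1}/\tN_n)^{q'}\le\tN_n^{1/4}$, so \eqref{rec} gives $\te_n=O(\tN_n^{1-q'})$. Hence $\|h_n\|=O(\tN_n^{\mu_1+1-q'})$, and $\sum_nh_n$ converges in $H^{q'-\mu_1-2}$.

Finally, let $f$ be odd and $w_n$ of type (even, odd). Then $\mF^{(n)}(w_n)$ is of type (odd, even), and $\mL$ exchanges the two types. Replacing $h_n$ by its (even, odd) part therefore preserves all the estimates above.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2}}\label{sec:end}

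Set $q:=\ta+2+2\tau+\tn$. We first remove the space average of the force. Let
\[
u_0:=(\om\cdot\pa_\ph)^{-1}f_0,\qquad a:=(\om\cdot\pa_\ph)^{-1}u_0,\qquad\tilde f(\ph,x):=f(\ph,x+a(\ph))-f_0(\ph),
\]
where the inverses are taken with zero average. If $(\tilde U,\tilde p)$ solves \eqref{euler} with the force $\tilde f$, then
\begin{equation}\label{galileo}
U(\ph,x):=u_0(\ph)+\tilde U(\ph,x-a(\ph)),\qquad p(\ph,x):=\tilde p(\ph,x-a(\ph))
\end{equation}
solve it with the force $f$, and $\la U\ra=\la\tilde U\ra$. If $f\in C^{q'}$, then $u_0,a,\tilde f\in C^{q'-2\tau-\tn}$. If $f$ is odd, then $u_0$ is even and $a,\tilde f$ are odd. So the statements on regularity and parity will follow from Proposition \ref{prop:NM} applied to $\tilde f$. Each exceptional set below is contained in a Borel set of the same outer measure, which we remove.

\medskip\noindent
{\sc Proof of Theorem \ref{thm1}.} Here constants may depend on $f$ and $\gamma$. Let $\mathtt b:=\ta+s_1+\tn+1$, and define $\tN_0$ by $R=\tN_0^{\tn+\mathtt b+1}$. Cover $[-R,R]^d$ by a grid of unit cubes. Discard the cubes which contain a point where $|\lm\cdot k|<\tN_0^{\mathtt b}$ for some $k$ with $|k|\le\tN_0$ and $j\ne0$. They lie in $C\tN_0^\tn$ slabs of width $C\tN_0^{\mathtt b}$, so their total measure is at most $CR^d\tN_0^{-1}$. On any other cube $Q$, set
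\[
v:=L^{-1}\Pi_{\tN_0}\PP\tilde f,\qquad w_0:=(v,-L^{-1}v).
\]
For the frequencies involved, $|\pa_\zeta^\alpha(\lm\cdot k)^{-1}|\le C\tN_0^{-\mathtt b}$ when $|\alpha|\le s_1$. Hence $\|w_0\|_*\le C\tN_0^{-\ta-1}$. Only the quadratic terms remain in $\mF^{(0)}(w_0)$, so \eqref{start} holds with $\epsilon=1$ when $R$ is large. Also $\om\in DC(\tN_0^{-1/2},\tau)$ for large $R$.

Proposition \ref{prop:NM} and \eqref{galileo} give a solution with $\|U-\zeta-u_0\|_{C^{\bar s}}\le C\tN_0^{-s}$ for all $\zeta\in[-R,R]^d$ outside a set of measure $CR^d\tN_0^{-1/2}$. The theorem follows for any $c<1/(2\tn+2\mathtt b+2)$. \qed

\medskip\noindent
{\sc Proof of Theorem \ref{thm2}.} Let $\tN_0:=\e^{-1/(8\ta)}$ and take also $c<1/(16\ta)$, so that $\om\in DC(\tN_0^{-1/2},\tau)$. The functions $u_0,a$ have $C^{\ta+2}$ norm at most $C\e\tN_0$, and $\|\tilde f\|_{C^{\ta+2}}\le C\e$. Thus \eqref{start} holds with $w_0=0$ and $\epsilon=C\e^{7/8}$. Outside a subset of $Q$ of measure $C\tN_0^{-1/2}\le\e^c$, we obtain a solution such that $u:=U-\zeta$ satisfies $\|u\|_{C^{s_1}}\le C\e^{7/8}$. The equation gives
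\[
p=\Delta^{-1}\dv(f-u\cdot\nabla u),\qquad u-L^{-1}f_{\rm sol}=-L^{-1}\PP(u\cdot\nabla u).
\]
Since $s_1\ge\bar s+\tau+\tn+3$, the $C^{\bar s}$ norms of these two functions are at most $C\e$ and $C\tN_0^{1/2}\e^{7/4}\le\e^{3/2}$, respectively. \qed

\medskip\noindent
{\sc Proof of Corollary \ref{cor}.} The first statement follows from Theorem \ref{thm1}. For the second, recall that the space average of a solution satisfies $\om\cdot\pa_\ph U_0=f_0$. Let $e$ be a unit vector in $\R^d$. If $\om\cdot\ell=0$ for some $\ell\ne0$, take $f=\cos(\ell\cdot\ph)e$. Otherwise choose $\ell_n$, with $|\ell_n|$ strictly increasing, such that $0<|\om\cdot\ell_n|\le|\ell_n|^{-n}$. Then $f=\sum_n(\om\cdot\ell_n)\cos(\ell_n\cdot\ph)e$ is smooth, and the Fourier coefficients of $U_0$ could not tend to zero. \qed

\begin{remark}\label{rem:fubini}
Let $\Omega\subset\R^{\nu+d}$ be bounded and open, and let $f$ be as in Theorem \ref{thm2}. Consider the pairs $(\om,\zeta)$ for which \eqref{euler} has a solution with $\la U\ra=\zeta$ and $\|U-\zeta\|_{H^{\bar s}},\|p\|_{H^{\bar s}}\le C\e^{3/4}$, where $\bar s>\tn+2$; if $f$ is odd, require the solution to be even. By compactness this set is closed. In a bounded set, the vectors $\om\notin DC(\e^c,\tau)$ have measure $O(\e^c)$. By Theorem \ref{thm2} and Fubini's theorem, the set covers $\Omega$ up to measure $O(\e^c)$. For $d=3$ and odd $f$, this is Theorem 1.1 of \cite{BM}.
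\end{remark}

\appendix
\section{Appendix}

We prove the two estimates on sublevel sets used in Sections \ref{sec:high} and \ref{sec:meas}. The first is a local variant of \cite[Theorem 17.1]{Ru}.

\begin{lemma}\label{lem:sublevel}
Let $W\subset\R^d$ be a cube of side at most $1$, and let $\phi:W\to\C$ satisfy $\|\phi\|_{C^{r+1}}\le1$. For $\delta\in(0,1)$,
\[
\Big|\Big\{\zeta\in W:|\phi(\zeta)|\le\delta,\ \max_{|\alpha|\le r}|\pa^\alpha\phi(\zeta)|>\delta^{3^{-r}}\Big\}\Big|\le C(d,r)\,\delta^{3^{-r}}.
\]
\end{lemma}

\begin{proof}
At a point of the set, let $m\in\{1,\dots,r\}$ be the least order at which some derivative exceeds $b:=\delta^{3^{-m}}$ in modulus. Then $|\psi|\le b^3$ and $|\pa_i\psi|>b$ at that point, for some $i$ and some derivative $\psi$ of $\phi$ of order $m-1$.

Fix $m,i,\psi$, and cut a segment of $W$ in the $i$-th direction into at most $3/b$ pieces of length at most $b/2$. On a piece containing a point with $|\pa_i\psi|>b$, we have $|\psi(\zeta)-\psi(\zeta')|\ge b|\zeta-\zeta'|/2$. So $\{|\psi|\le b^3\}$ meets that piece in a set of length at most $4b^2$. The total length is at most $12b\le12\delta^{3^{-r}}$, and Fubini's theorem concludes the proof.
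\end{proof}

A semialgebraic set has \emph{complexity} at most $C_0$ if it is a Boolean combination of at most $C_0$ polynomial inequalities of degree at most $C_0$. The complexity of a function is that of its graph. We use the following standard facts, see \cite[Chapter 4]{YC}. Sets obtained from sets of bounded complexity by a fixed first-order formula have bounded complexity. A semialgebraic function on a cube is $C^1$ on an open semialgebraic subset of full measure. A semialgebraic subset of a unit cube has at most $C$ connected components, and any two points of a component are joined inside it by a piecewise $C^1$ curve of length at most $C$. Here $C$ depends only on the dimension and on the complexity.

\begin{lemma}\label{lem:semi}
Let $h:W\to\R^m$ be semialgebraic, of complexity at most $C_0$, on a cube $W\subset\R^d$ of side at most $1$. Let $\gamma>0$. Then $W$ is the union of a null set, of at most $C$ \emph{flat} sets, on each of which the oscillation of $h$ is at most $\gamma$, and of a \emph{steep} set $S$ such that
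\[
|\{\zeta\in S:|h(\zeta)-z|\le\delta\}|\le C\delta/\gamma\qquad\forall z\in\R^m,\ \delta>0 .
\]
The constant $C$ depends only on $d,m,C_0$.
\end{lemma}

\begin{proof}
Restrict to the open set where $h$ is $C^1$. The subset where $|\pa_ih_a|<\gamma/C'$ for all $i,a$ has bounded complexity. If $C'=C'(d,m,C_0)$ is large, the oscillation of $h$ on each of its components is at most $\gamma$, by the bound on connecting curves. These components are the flat sets.

The remaining set $S$ is the union of the $2dm$ sets $\{\pm\pa_ih_a\ge\gamma/C'\}$. Each line in the $i$-th direction meets such a set in a bounded number of intervals. On each interval $h_a$ is monotone, with slope at least $\gamma/C'$ in modulus. The estimate follows from Fubini's theorem.
\end{proof}

\end{document}
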